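\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,enumerate,hyperref,geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{ex}{Example}

\def\NN{{\mathbb N}}
\def\RR{{\mathbb R}}
\def\TT{{\mathbb T}}
\def\ZZ{{\mathbb Z}}
\def\PP{{\mathbb P}}
\def\EE{{\mathbb E}}
\def\scrA{{\mathcal A}}
\def\scrE{{\mathcal E}}
\def\scrG{{\mathcal G}}
\def\scrL{{\mathcal L}}
\def\scrN{{\mathcal N}}
\def\scrP{{\mathcal P}}
\def\one{{\mathbf 1}}
\def\dist{\operatorname{dist}}
\def\meas{\operatorname{meas}}
\def\vol{\operatorname{vol}}
\def\Var{\operatorname{Var}}

\numberwithin{equation}{section}

\title{Pair correlation and Poisson statistics along the primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The fractional parts of a typical polynomial of fixed degree are expected to have the local statistics of a Poisson process. We prove this, unconditionally and to all orders, when the argument runs over the primes. For example, for every real $\alpha$ the gap distribution of $\alpha p^2+\beta p$ modulo one, $p\leq N$, converges in measure (with respect to $\beta$) to the exponential law. For almost every $\beta$ it converges along a set of $N$ of logarithmic density one. The same holds in every degree, for dense subsets of the primes, for sums of two squares, and on flat tori. The proof shows that, for a shear-invariant point process, a sub-Poisson pair correlation and upper bounds of sieve quality already imply the full Poisson law.
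\end{abstract}

\maketitle

\section{Introduction}

Take $M$ points on the circle $\TT=\RR/\ZZ$, and let $s_1,\ldots,s_M$ be the gaps between neighbours, multiplied by $M$ so that their mean is one. If the points are independent and uniformly distributed, then almost surely
\begin{equation}\label{gap}
\lim_{M\to\infty}\frac{\#\{j\leq M\mid s_j\leq s\}}{M}=1-e^{-s}\qquad(s>0).
\end{equation}
More generally, the numbers of points in disjoint intervals on the scale $1/M$, shifted together to a random position, become independent Poisson variables. A deterministic sequence with these properties is said to have {\em Poisson local statistics}. Usually only the pair correlation is within reach. It is called Poisson if the number of ordered pairs at distance at most $s/M$ is asymptotic to $2sM$. This forces uniform distribution \cite{ALP,GL}. Marklof \cite{Marklof} extended the implication to compact Riemannian manifolds, and showed that a one-sided, {\em sub-Poisson} bound suffices there. Pair correlation does not force \eqref{gap}, however. The sequence $\sqrt n$ (squares omitted) has Poisson pair correlation \cite{EMV} and a non-exponential gap distribution \cite{EM}. One would like to know what must be added to pair correlation to obtain the whole Poisson law.

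The main test case is that of polynomials. Rudnick and Sarnak \cite{RS} proved that $\alpha n^d$, $d\geq2$, has Poisson pair correlation for almost every $\alpha$, and conjectured \eqref{gap}. For quadratic polynomials with random coefficients, the first four moments of the number of points in a short interval are Poisson \cite{Pellegrinotti}, but sufficiently high moments are not \cite{Sinai}. Rudnick, Sarnak and Zaharescu \cite{RSZ} obtained Poisson statistics for $\alpha n^2$ along a subsequence, for a null set of well approximable $\alpha$. Recently Lutsko, Rome and Technau \cite{LRT} proved that the $k$-point correlation of $\alpha n^d$ is Poisson for almost every $\alpha$ if $d>(2k)^{4k}$. For fixed $d$ this covers finitely many $k$, and so does not determine the gap distribution. The full law is known far from polynomial growth, for typical dilates of lacunary sequences \cite{RZ} and for $\alpha(\log n)^A$ with $A>1$ \cite{LT}. Along the primes, the pair correlation of $\alpha p^d$, $d\geq2$, is Poisson for almost every $\alpha$ by \cite{ALL}, while that of $\alpha p$ is not \cite{Walker}.

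In this paper we prove the full Poisson law for polynomials of any fixed degree evaluated at the primes, with arbitrary leading coefficient and typical lower coefficients. The simplest instance is as follows. Fix $\alpha\in\RR$, and let $s_j$ be the normalised gaps of the $M=\pi(N)$ points $\alpha p^2+\beta p \bmod 1$ with $p\leq N$. Then for every $\delta>0$ there is $c>0$ such that, uniformly in $\alpha$,
\begin{equation}\label{main-intro}
\meas\Big\{\beta\in[0,1] \;\Big|\; \sup_{s>0}\Big|\frac{\#\{j\leq M\mid s_j\leq s\}}{M}-(1-e^{-s})\Big|>\delta\Big\}=O\big((\log N)^{-c}\big).
\end{equation}
It follows that, for almost every $\beta$, \eqref{gap} holds along a set of $N$ of logarithmic density one. For $\alpha=0$ an exceptional set of $N$ is unavoidable. We obtain the same results for the joint distribution of the counts in any number of intervals, and the primes may be replaced by any subset of positive lower relative density. We are not aware of an earlier proof of \eqref{gap} for a polynomial sequence of fixed degree and a set of coefficients of positive measure, even along a subsequence. We do not settle the conjecture of Rudnick and Sarnak, where $n$ runs over all integers, nor the case $\alpha p^d$ with $d\geq 2$ and no lower order terms.

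Poisson laws for primes are traditionally deduced from the Hardy--Littlewood conjectures, following Gallagher \cite{Gallagher}. The known averaged forms of these conjectures, such as \cite{GT}, do not seem to reach \eqref{main-intro}, where the relevant $k$-tuples form a polynomially sparse set defined by nonlinear inequalities. We use no asymptotic formula for prime tuples. The only arithmetic input is an upper bound sieve, which loses a factor of about $k!$. What makes up for this loss is a symmetry. A small change of $\beta$ shears the planar set of points $(p,\alpha p^2+\beta p)$. If a correlation function were not Poisson, then, by averaging over shears, the location of many points could be predicted very accurately from a small sample of the others. The sieve shows that the primes are not that predictable.

By duality, a shear-invariant point process is a stationary process of lines in the plane. Davidson \cite{Davidson} asked whether such a process, in the absence of parallel lines, must be a mixture of Poisson processes. This is true under regularity assumptions on conditional intensities \cite{Papangelou,Kallenberg76}, and false in general because of lattices \cite{Kallenberg77}. Our criterion belongs to this circle of ideas, but is quantitative and has hypotheses that a sieve can verify. The sampling step is adapted from the argument of Katz and Trevisan \cite{KT} for locally decodable codes. We prove the criterion in Section \ref{sec1}, and apply it to the primes and other sifted sets in Section \ref{sec2}. Flat tori are treated in the appendix.

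\section{Shear-invariant point processes}\label{sec1}

A {\em configuration} is a locally finite multiset in the strip $(0,1]\times\RR$. We identify it with its counting measure, and regard repeated points as distinct. Let $\xi$ be a random configuration. For an interval $I\subset\RR$ put $\xi[I]=\xi((0,1]\times I)$. We write $|\cdot|$ for length or area, and $(t)_m=t(t-1)\cdots(t-m+1)$. The {\em shears} are the maps
\begin{equation}
T_{a,b}(x,y)=(x,y+a+bx),\qquad a,b\in\RR .
\end{equation}

Given a large integer $L$, divide the window $W=(0,1]\times(-3L,3L]$ into the $6L^5$ {\em cells} $(x-L^{-2},x]\times(y-L^{-2},y]$ with $(x,y)\in W\cap L^{-2}\ZZ^2$. We call $(x,y)$ the {\em corner} of its cell. Consider the following conditions, in which $\Lambda\geq1$.
\begin{enumerate}[(P1)]
\item For all $a,b\in\RR$, the configurations $T_{a,b}\xi$ and $\xi$ have the same law.
\item $\EE\,\xi[I]=|I|$ and $\Var\xi(J\times I)\leq|I|$ for all intervals $J\subset(0,1]$ and $I\subset\RR$ with $|I|\leq L$.
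\item There is an event $\scrG$ with $\PP(\scrG)\geq1-L^{-1}$ such that, for every union of cells $A$ and every integer $1\leq m\leq L$,
\begin{equation}\label{P3}
\EE\big[\one_\scrG\,(\xi(A))_m\big]\leq(\Lambda m|A|)^m .
\end{equation}
\end{enumerate}
The variance bound in (P2) is a sub-Poisson condition on the pair correlation. By (P1) and (P2) there is a probability measure $\mu$ on $(0,1]$ with $\EE\,\xi(J\times I)=\mu(J)|I|$.

\begin{ex}
The Poisson process of intensity one has $\EE(\xi(A))_m=|A|^m$, and satisfies all three conditions with $\Lambda=1$. Thus \eqref{P3} allows a loss of $(\Lambda m)^m$.
\end{ex}

\begin{ex}
Let $\xi$ consist of the points $(n/N,N(\beta n-\gamma+l))$ with $1\leq n\leq N$ and $l\in\ZZ$, where $\beta,\gamma$ are independent and uniform in $[0,1]$. Then (P1) and (P2) hold for $L<N$, as in Section \ref{sec2}. But the gaps of the sequence $\beta n$ take at most three values. Hence (P3) cannot be omitted below.
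\end{ex}

We consider a sequence of processes, each with its own $L$ and $\Lambda$, such that $L\to\infty$ and $\Lambda=L^{o(1)}$. All statements are for sufficiently large $L$.

\begin{thm}\label{thm1}
Assume {\rm(P1)--(P3)}. Let $\omega$ be a random variable such that $(\omega,T_{a,0}\xi)$ has the same law as $(\omega,\xi)$ for every $a\in\RR$. Fix disjoint bounded intervals $I_1,\ldots,I_r$, integers $k_1,\ldots,k_r\geq0$ and $\delta>0$. Then there is $c>0$, depending only on these data, such that with probability $1-O(L^{-c})$
\begin{equation}\label{concl}
\Big|\PP\big(\xi[I_1]=k_1,\ldots,\xi[I_r]=k_r\,\big|\,\omega\big)-\prod_{j=1}^r\frac{|I_j|^{k_j}}{k_j!}e^{-|I_j|}\Big|\leq\delta .
\end{equation}
\end{thm}

We prepare the proof with five lemmas. Let $X$ be the configuration obtained from the restriction $\xi|_W$ by moving each point to the corner of its cell. A {\em tube} is a set $\{(x,y)\mid |y+a+bx|\leq1\}$ with $a\in\RR$ and $|b|\leq L$. Put $Q=\Lambda(\log L)^2=L^{o(1)}$. A configuration in $W$ is {\em tame} if no tube contains more than $Q$ of its points. A tame configuration has at most $L^{1+o(1)}$ points.

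\begin{lem}\label{lem1}
There is an event $\scrG'\subset\scrG$ with $\PP(\scrG')\geq1-2L^{-1}$ on which $\xi|_W$ and $X$ are tame.
\end{lem}

\begin{proof}
Every tube lies in a set $\{|y+a+bx|\leq2\}$ with $a,b\in\ZZ$ and $|b|\leq L$. Only $O(L^2)$ of these sets meet $W$. The cells meeting one of them form a set $A$ of area $O(1)$. With $m=\lceil\log L\rceil$, Markov's inequality and \eqref{P3} give
\begin{equation}
\PP\big(\scrG\cap\{\xi(A)>Q\}\big)\leq\Big(\frac{\Lambda m|A|}{Q-m}\Big)^m\leq L^{-10}.
\end{equation}
Remove these $O(L^2)$ events from $\scrG$, and note that $X(A)=\xi(A)$.
\end{proof}

We write $\EE'Y=\EE[\one_{\scrG'}Y]$. For the next three lemmas fix an integer $k\geq0$, and put
\begin{equation}\label{param}
\eta=\frac1{40(k+1)},\qquad 0<\epsilon\leq\frac\eta5,\qquad D=\lceil L^\epsilon\rceil,\qquad R=D^4 .
\end{equation}
Let $I_1,\ldots,I_k,I\subset[-L^\epsilon,L^\epsilon]$ be intervals of length $O(1)$, not necessarily disjoint, and let $J\subset(0,1]$ be an interval. All estimates will be uniform in these intervals. For a configuration $\zeta$, let $F(\zeta)$ be the number of $k$-tuples of distinct points $(x_j,y_j)$ of $\zeta$ such that
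\begin{equation}\label{Fdef}
y_j\in I_j,\qquad \dist(x_j,J)>D^{-1}\qquad(j=1,\ldots,k).
\end{equation}
(For $k=0$ we have $F=1$.) Set
\begin{equation}
\varphi=\one_I-|I|R^{-1}\one_{[0,R]} .
\end{equation}
This function is supported in $[-R,R]$ and has integral zero. Its $L^1$ norm and total variation are $O(1)$, and $\int|y\varphi(y)|\,dy=O(R)$. For $\zeta$ in $W$ define
\begin{equation}\label{udef}
u_\zeta(x,y)=\frac1L\int_0^L\!\!\int_0^L F(T_{a,b}\zeta)\,\varphi(y+a+bx)\,da\,db .
\end{equation}
This averages $F$ over the shears that move $(x,y)$ near the horizontal axis. One may think of it as a prediction of whether there is a point at $(x,y)$. If $\zeta$ is tame, then $F(T_{a,b}\zeta)\leq L^{o(1)}$ throughout the range of integration. The next lemma says that $u_\zeta$ is then small on nearly all of $W$.

\begin{lem}\label{lem2}
If $\zeta$ is tame, then $|u_\zeta|\leq L^{o(1)}$, the oscillation of $u_\zeta$ on each cell is at most $L^{-1+o(1)}$, and
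\begin{equation}\label{radon}
\int_0^1\!\!\int_\RR|u_\zeta(x,y)|^2\,dy\,dx\leq R\,L^{o(1)} .
\end{equation}
\end{lem}

\begin{proof}
The first bound follows from $\|\varphi\|_1=O(1)$. For the second, note that $y+bx$ varies by at most $2/L$ on a cell, and that $\int|\varphi(t+a)-\varphi(t'+a)|\,da=O(|t-t'|)$.

The third is the usual $L^2$ estimate for the Radon transform. Let $f(a,b)=F(T_{a,b}\zeta)$ on $[0,L]^2$, and $f=0$ elsewhere. The Fourier transform of $u_\zeta(x,\cdot)$ at $\tau$ is $L^{-1}\widehat\varphi(\tau)\widehat f(-\tau,-\tau x)$. By Plancherel's theorem and the substitution $\sigma=-\tau x$, the integral in \eqref{radon} is at most
\begin{equation}
\frac1{L^2}\int_\RR\!\int_\RR\frac{|\widehat\varphi(\tau)|^2}{|\tau|}\,|\widehat f(-\tau,\sigma)|^2\,d\sigma\,d\tau
\leq\frac{\|f\|_2^2}{L^2}\,\sup_{\tau\neq0}\frac{|\widehat\varphi(\tau)|^2}{|\tau|}.
\end{equation}
We have $\|f\|_2^2\leq L^{2+o(1)}$ and $\widehat\varphi(\tau)=O(1)$. Since $\varphi$ has integral zero, also $\widehat\varphi(\tau)=O(R|\tau|)$. The supremum is therefore $O(R)$.
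\end{proof}

The following lemma is deterministic. It states that the set where $u_\zeta$ is large is determined by a small sample of $\zeta$, and so has few possible positions. We use McDiarmid's inequality \cite{McDiarmid}: if a function $g$ of independent random variables changes by at most $c_q$ when the $q$th variable is changed, then $\PP(|g-\EE g|\geq t)\leq2\exp(-2t^2/\sum_qc_q^2)$.

\begin{lem}\label{lem3}
There is a family $\scrA$ of at most $\exp(L^{1-8\eta})$ sets, each a union of cells of total area at most $L^{3\eta}$, with the following property. For every tame configuration $\zeta$ consisting of corners there is $A\in\scrA$ such that
\begin{equation}
|u_\zeta(x,y)|\leq4L^{-\eta}\quad\text{for all corners $(x,y)\notin A$ with $x\in J$.}
\end{equation}
\end{lem}

\begin{proof}
Put $\rho=L^{-10\eta}$ and $t=L^{-\eta}$. For a configuration $\zeta'$ of corners, let $A(\zeta')$ be the union of the cells whose corner $(x,y)$ satisfies $x\in J$ and $\rho^{-k}|u_{\zeta'}(x,y)|>3t$. Let $\scrA$ consist of those sets $A(\zeta')$ for which $\#\zeta'\leq L^{1-9\eta}$ and $|A(\zeta')|\leq L^{3\eta}$. Then
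\begin{equation}
\#\scrA\leq(6L^5+1)^{L^{1-9\eta}}\leq\exp(L^{1-8\eta}).
\end{equation}

Given $\zeta$, form $\zeta'$ by keeping each point of $\zeta$ independently with probability $\rho$. Fix a corner $(x,y)$ with $x\in J$. Since $F$ counts $k$-tuples of distinct points, $\rho^{-k}u_{\zeta'}(x,y)$ has mean $u_\zeta(x,y)$. Adding or removing one point $q=(x_q,y_q)$ changes $F(T_{a,b}\zeta')$ by at most $L^{o(1)}$, because $\zeta$ is tame. There is no change unless
\begin{equation}
|x_q-x|>D^{-1}\quad\text{and}\quad y_q+a+bx_q\in I_1\cup\cdots\cup I_k .
\end{equation}
The map $(a,b)\mapsto(y+a+bx,\;y_q+a+bx_q)$ has Jacobian $|x_q-x|$. Hence $\rho^{-k}u_{\zeta'}(x,y)$ changes by at most $c_q=\rho^{-k}DL^{-1+o(1)}$. As $\#\zeta\leq L^{1+o(1)}$ and $\rho^{-2k}\leq L^{1/2}$, we have $\sum_qc_q^2\leq L^{-1/2+2\epsilon+o(1)}$. McDiarmid's inequality shows that
\begin{equation}\label{approx}
|\rho^{-k}u_{\zeta'}(x,y)-u_\zeta(x,y)|\leq t
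\end{equation}
fails with probability at most $2\exp(-L^{1/3})$. There are only $6L^5$ corners, and $\#\zeta'\leq2\rho\,\#\zeta$ with probability at least $\frac12$. We may therefore choose $\zeta'$ with $\#\zeta'\leq L^{1-9\eta}$ such that \eqref{approx} holds at all corners with $x\in J$.

Take $A=A(\zeta')$. At the corners outside $A$ with $x\in J$ we have $|u_\zeta|\leq4t$. At the corners in $A$ we have $|u_\zeta|>2t$, and so $|u_\zeta|>t$ on all of $A$ by Lemma \ref{lem2}. Now \eqref{radon} gives $|A|\leq L^{2\eta+4\epsilon+o(1)}\leq L^{3\eta}$. Thus $A\in\scrA$.
\end{proof}

\begin{lem}\label{lem4}
Let $Y(\zeta)=F(\zeta)\sum_{(x,y)\in\zeta,\;x\in J}\varphi(y)$. Then $|\EE'Y(\xi)|\leq L^{-\eta+o(1)}$.
\end{lem}

\begin{proof}
Let $(a,b)\in[0,L]^2$. The value $Y(T_{a,b}\xi)$ depends only on the points with $|y+a+bx|\leq R$, and these lie in $W$. On $\scrG'$, both $|Y(T_{a,b}\xi)|$ and $|Y(T_{a,b}X)|$ are therefore bounded by a constant $Q_1=O(Q^{k+1})=L^{o(1)}$. Apply (P1) to the bounded function $Y\one_{\{|Y|\leq Q_1\}}$. Since $\PP(\scrG')\geq1-2L^{-1}$, this gives
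\begin{equation}\label{inv}
\EE'Y(\xi)=\EE'Y(T_{a,b}\xi)+O(L^{-1+o(1)}).
\end{equation}

Next, $Y(T_{a,b}\xi)=Y(T_{a,b}X)$ unless $\xi$ has a point in a cell that meets one of $O(1)$ lines of slope $-b$, or one of $O(1)$ vertical segments of length $O(R)$. These come from the endpoints of the intervals in the definition of $Y$. The cells in question have total area $O(L^{-1})$. By \eqref{P3} with $m=1$, we may replace $\xi$ by $X$ on the right of \eqref{inv}. Averaging over $(a,b)\in[0,L]^2$ and using \eqref{udef}, we obtain
\begin{equation}\label{sumu}
\EE'Y(\xi)=\EE'\Big[\frac1L\sum_{(x,y)\in X,\;x\in J}u_X(x,y)\Big]+O(L^{-1+o(1)}).
\end{equation}

Put $m=\lceil L^{1-7\eta}\rceil$. For each $A\in\scrA$, Markov's inequality and \eqref{P3} yield
\begin{equation}
\PP\big(\scrG\cap\{\xi(A)\geq L^{1-\eta}\}\big)\leq\Big(\frac{\Lambda mL^{3\eta}}{\frac12L^{1-\eta}}\Big)^m\leq(4\Lambda L^{-3\eta})^m\leq\exp(-L^{1-7\eta}).
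\end{equation}
This outweighs the cardinality of $\scrA$. So on $\scrG'$, outside an event of probability at most $L^{-1}$, we have $X(A)=\xi(A)<L^{1-\eta}$ for all $A\in\scrA$ simultaneously. In that case choose $A$ by Lemma \ref{lem3} with $\zeta=X$. In the sum in \eqref{sumu}, the points in $A$ contribute at most $L^{1-\eta+o(1)}$ by Lemma \ref{lem2}. The other points contribute at most $4L^{-\eta}\#X\leq L^{1-\eta+o(1)}$. On the exceptional event the sum is still at most $L^{1+o(1)}$ in absolute value. The lemma follows.
\end{proof}

We can now compute all correlations. Let $Z(I_1,\ldots,I_k)$ be the number of $k$-tuples of distinct points $(x_j,y_j)$ of $\xi$ with $y_j\in I_j$ for all $j$.

\begin{lem}\label{lem5}
Fix $k\geq1$ and $0<\epsilon\leq1/(200k)$. Uniformly for intervals $I_1,\ldots,I_k\subset[-L^\epsilon,L^\epsilon]$ of length $O(1)$,
\begin{equation}\label{moments}
\EE'Z(I_1,\ldots,I_k)=|I_1|\cdots|I_k|+O(L^{-\epsilon+o(1)}).
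\end{equation}
\end{lem}

\begin{proof}
For $k=0$, where $Z=1$, formula \eqref{moments} holds by Lemma \ref{lem1}. We pass from $k$ to $k+1$, with $\epsilon\leq1/(200(k+1))$, and write $I=I_{k+1}$. Use the notation \eqref{param}, and partition $(0,1]$ into $D$ intervals $J$ of equal length. Let $F_J=F(\xi)$ be given by \eqref{Fdef}. Let $A_J$ be the union of the cells that meet
\begin{equation}
\{x\mid\dist(x,J)\leq D^{-1}\}\times(I_1\cup\cdots\cup I_k\cup I),
\end{equation}
so that $|A_J|=O(D^{-1})$. On $\scrG'$, tameness gives
\begin{align}
0&\leq Z(I_1,\ldots,I_k,I)-\sum_JF_J\,\xi(J\times I)\leq L^{o(1)}\sum_J(\xi(A_J))_2,\label{near1}\\
0&\leq Z(I_1,\ldots,I_k)-F_J\leq L^{o(1)}\xi(A_J).\label{near2}
\end{align}
By \eqref{P3}, applying $\EE'$ to either right hand side gives at most $D^{-1}L^{o(1)}$.

Now write
\begin{equation}
F_J\,\xi(J\times I)=F_J\sum_{(x,y)\in\xi,\;x\in J}\varphi(y)+|I|\,F_J\,\frac{\xi(J\times[0,R])}{R}.
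\end{equation}
Lemma \ref{lem4} applies to the first term. By (P2), the last fraction has mean $\mu(J)$ and variance at most $R^{-1}=D^{-4}$. Since $F_J\leq L^{o(1)}$ on $\scrG'$ and $\eta\geq5\epsilon$, we get
\begin{equation}
\EE'\big[F_J\,\xi(J\times I)\big]=|I|\,\mu(J)\,\EE'F_J+O(D^{-2}L^{o(1)}).
\end{equation}
Sum over $J$, and use \eqref{near1}, \eqref{near2} and $\sum_J\mu(J)=1$. This yields
\begin{equation}
\EE'Z(I_1,\ldots,I_k,I)=|I|\,\EE'Z(I_1,\ldots,I_k)+O(D^{-1}L^{o(1)}),
\end{equation}
which completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Choose $\ell\in\NN$ such that $I_0=[-\ell,\ell]$ contains $I_1,\ldots,I_r$, and let $\scrE$ be the event $\xi[I_0]\leq\ell Q$. Fix $K\geq1$ and put $\epsilon=1/(400K)$. For integers $m_j\geq0$ with $m_1+\cdots+m_r\leq K$, set
\begin{equation}
Z^*(\xi)=\one_\scrE\prod_{j=1}^r(\xi[I_j])_{m_j},\qquad z=\prod_{j=1}^r|I_j|^{m_j}.
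\end{equation}
Note that $Z^*\leq L^{o(1)}$ for every configuration. Let $n=\lfloor L^\epsilon/(4\ell)\rfloor$ and $Z_i=Z^*(T_{3\ell i,0}\xi)$ for $i=1,\ldots,n$.

On $\scrG'$ the indicator in $Z_i$ equals one. So $Z_i$ is a count of the kind in Lemma \ref{lem5}, in which the interval $I_j-3\ell i$ is repeated $m_j$ times. For $i\neq i'$ the product $Z_iZ_{i'}$ is also such a count, of order at most $2K$, because the two translates of $I_0$ are disjoint. The complement of $\scrG'$ contributes $O(L^{-1+o(1)})$ to each expectation. Hence
\begin{equation}
\EE Z_i=z+O(L^{-\epsilon+o(1)}),\qquad \EE Z_iZ_{i'}=z^2+O(L^{-\epsilon+o(1)})\quad(i\neq i'),
\end{equation}
while $Z_i^2\leq L^{o(1)}$. By the assumption on $\omega$ we have $\EE[Z_i|\omega]=\EE[Z^*|\omega]$. Jensen's inequality therefore gives
\begin{equation}\label{conc}
\EE\big(\EE[Z^*|\omega]-z\big)^2\leq\EE\Big(\frac1n\sum_{i=1}^nZ_i-z\Big)^2\leq L^{-\epsilon+o(1)}.
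\end{equation}

A product of Poisson laws is determined by its moments. By the method of moments there are thus $K$ and $0<\delta'<\delta/2$ with the following property. Suppose all factorial moments of a measure on $\ZZ_{\geq0}^r$ of order at most $K$, including the total mass, lie within $\delta'$ of the corresponding values $z$. Then its mass at $(k_1,\ldots,k_r)$ lies within $\delta/2$ of the product in \eqref{concl}. We apply this to the conditional law of $(\xi[I_j])_j$ given $\omega$, restricted to $\scrE$. By \eqref{conc} and Chebyshev's inequality, the hypothesis holds with probability $1-O(L^{-\epsilon/2})$. Its order zero case shows that $\PP(\scrE|\omega)\geq1-\delta'$, and \eqref{concl} follows.
\end{proof}

\section{Sifted sequences}\label{sec2}

Let $0<\kappa\leq1$. We call $S\subset\NN$ {\em sifted of dimension $\kappa$} if
\begin{equation}\label{size}
M:=\#(S\cap[1,N])=N(\log N)^{-\kappa+o(1)}\qquad(N\to\infty),
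\end{equation}
and there is a set $\scrP$ of primes with
\begin{equation}\label{dim}
\sum_{p\in\scrP,\;p\leq z}\frac1p\geq\kappa\log\log z-O(1)
\end{equation}
such that no $n\in S$ is divisible exactly once by a prime $p\in\scrP$ with $p<n$.

\begin{ex}
The primes are sifted of dimension one, and so is every subset of the primes of relative density $(\log N)^{-o(1)}$. The sums of two squares are sifted of dimension $\frac12$, by Landau's theorem, with $\scrP$ the primes congruent to $3$ modulo $4$.
\end{ex}

Let $(\theta_n)_{n\in\ZZ}$ be any stationary random sequence in $\TT$, and let $\beta\in\TT$ be uniform and independent of it. We study the $M$ points
\begin{equation}\label{points}
\theta_n+\beta n\in\TT,\qquad n\in S,\quad n\leq N .
\end{equation}

\begin{ex}\label{ex-poly}
Fix $d\geq2$ and $\alpha\in\RR$, and let $\theta_n=\alpha n^d+\alpha_{d-1}n^{d-1}+\cdots+\alpha_0$ with $\alpha_0,\ldots,\alpha_{d-1}$ independent and uniform in $\TT$. The shift $n\mapsto n+1$ acts on these coefficients by a unipotent affine map of $\TT^d$, so the sequence is stationary. Adding $\beta n$ does not change its law, and $\alpha_0$ merely rotates the points. Thus \eqref{points} covers polynomials with any given leading coefficient and Lebesgue-random lower coefficients. For $d=2$ this is the family in \eqref{main-intro}.
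\end{ex}

For disjoint bounded intervals $I_1,\ldots,I_r$ and integers $k_1,\ldots,k_r\geq0$, let $P_N$ be the Lebesgue measure of the set of $\gamma\in\TT$ such that, for each $j$, the arc $\gamma+M^{-1}I_j$ contains exactly $k_j$ of the points \eqref{points}. Let $G_N(s)$ be the proportion of their normalised gaps that are at most $s$. Both quantities are functions of $\omega=((\theta_n)_n,\beta)$. Our main result is the following.

\begin{thm}\label{thm2}
Let $S$ be sifted of dimension $\kappa\in(0,1]$, and let $\delta>0$.
\begin{enumerate}[{\rm(i)}]
\item For each choice of the $I_j$ and $k_j$ there is $c>0$ such that
\[
\PP\Big(\Big|P_N-\prod_{j=1}^r\frac{|I_j|^{k_j}}{k_j!}e^{-|I_j|}\Big|>\delta\Big)=O\big((\log N)^{-c}\big).
\]
\item There is $c>0$ such that
\[
\PP\Big(\sup_{s>0}|G_N(s)-(1-e^{-s})|>\delta\Big)=O\big((\log N)^{-c}\big).
\]
\item Almost surely there is a set of $N$ of logarithmic density one along which $G_N$ and all $P_N$ converge to these Poisson limits.
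\end{enumerate}
The constants in {\rm(i)} and {\rm(ii)} do not depend on the law of $(\theta_n)_n$.
\end{thm}

In this generality, (iii) cannot be improved to convergence along all $N$. The obstruction is the one used by Walker \cite{Walker}. Let $S$ be the primes and $\theta_n=0$. By Khintchine's theorem, almost every $\beta$ has infinitely many approximations $|\beta-a/q|<(q^2\log q\log\log q)^{-1}$. Choose $N$ with $\pi(N)=2q$. Then all the points $\beta p$, $p\leq N$, lie within $O((q\log\log q)^{-1})$ of the $q$ multiples of $1/q$. Hence at least half of the normalised gaps are $O(1/\log\log q)$.

Theorem \ref{thm2} will follow from Theorem \ref{thm1} and a standard sieve estimate. We include the proof of the latter, since we need uniformity in the number of forms.

\begin{lem}\label{lem6}
Let $N$ be large, $H=\lfloor\sqrt N\rfloor$ and $1\leq m\leq(\log N)^{1/2}$. For distinct integers $n_1,\ldots,n_m\in[-N,N]$,
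\begin{equation}\label{sieve}
\frac1H\#\{1\leq h\leq H\mid n_1+h,\ldots,n_m+h\in S\}\leq\Big(\frac{Cm\log\log N}{(\log N)^\kappa}\Big)^m,
\end{equation}
where $C$ depends only on $S$.
\end{lem}

\begin{proof}
Put $z=H^{1/(40m)}$ and $V=H^{1/10}$. In this proof $p$ runs over the primes in $\scrP$ up to $z$. Let $\Omega_p$ be the set of classes $h$ modulo $p^2$ for which some $n_j+h$ is divisible by $p$ exactly once. Let $g_p=\#\Omega_p/p^2$, so that $0<g_p\leq m/p$. Apart from at most $mz$ values, every $h$ counted in \eqref{sieve} avoids all the $\Omega_p$. If some $g_p=1$ there are no such $h$, so we may assume $g_p<1$.

For a squarefree product $e$ of such primes, the number of $h\leq H$ lying in $\Omega_p$ for all $p\mid e$ is $H\prod_{p\mid e}g_p+r_e$, with $|r_e|\leq e^2$. Selberg's sieve \cite[Chapter 7]{FI} bounds the number of $h\leq H$ avoiding all $\Omega_p$ by
\begin{equation}
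\frac HG+\sum_{e_1,e_2\leq V}|r_{[e_1,e_2]}|\leq\frac HG+V^6,\qquad G=\sum_{e\leq V}\;\prod_{p\mid e}\frac{g_p}{1-g_p},
\end{equation}
where $e,e_1,e_2$ run over such products. Form a random $e$ by including each $p$ independently with probability $g_p$. Then $G\prod_p(1-g_p)=\PP(e\leq V)$. Since
\begin{equation}
\EE\log e=\sum_pg_p\log p\leq2m\log z=\tfrac12\log V,
\end{equation}
Markov's inequality gives $G^{-1}\leq2\prod_p(1-g_p)\leq2\exp(-\sum_pg_p)$.

Let $\Delta_j=\prod_{i<j}(n_j-n_i)$. The $n_j$ occupy exactly $m-\#\{j\mid p \text{ divides }\Delta_j\}$ classes modulo $p$, and each such class contributes $(p-1)/p^2$ to $g_p$. As $\Delta_j$ has at most $(\log N)^2$ prime factors, we have $\sum_{p\mid\Delta_j}1/p\leq\log\log\log N+O(1)$. By \eqref{dim},
\begin{equation}
\sum_pg_p\geq m\big(\kappa\log\log z-\log\log\log N-O(1)\big).
\end{equation}
Since $\log z\gg(\log N)/m$ and $\kappa\leq1$, the term $G^{-1}$ satisfies a bound of the form \eqref{sieve}. Finally, $(V^6+mz)/H\leq2H^{-2/5}\leq(\log N)^{-m}$.
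\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (i)]
Let $\gamma\in\TT$ be uniform and independent of $\omega$, and put $\psi_n=\theta_n+\beta n-\gamma$. The sequence $(\psi_n)_{n\in\ZZ}$ is stationary. Its terms are uniform and pairwise independent, because for $n\neq n'$ the map $(\beta,\gamma)\mapsto(\beta n-\gamma,\beta n'-\gamma)$ is a surjective endomorphism of $\TT^2$. Define
\begin{equation}
\Theta=\big\{(n/N,y)\;\big|\;n\in\ZZ,\ y/M\equiv\psi_n\bmod 1\big\},
\end{equation}
and let $\xi$ consist of the points of $\Theta$ with $n\in S$ and $n\leq N$. Then $P_N$ is the conditional probability in \eqref{concl}. We verify the hypotheses of Theorem \ref{thm1} with $L=\lfloor(\log N)^{\kappa/12}\rfloor$.

The shear $T_{a,b}$ is realised by the translation $(\beta,\gamma)\mapsto(\beta+\frac b{MN},\gamma-\frac aM)$. This proves (P1) and the assumption on $\omega$. For $|I|\leq L$, the count $\xi(J\times I)$ is a sum of at most $M$ pairwise independent indicators of mean $|I|/M$, with exactly $M$ terms if $J=(0,1]$. This proves (P2).

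Extend the division into cells to $(-1,2]\times(-3L,3L]$. Let $\scrG$ be the event that each of these $18L^5$ cells contains at most $2N/(ML^4)$ points of $\Theta$. The number of points in a cell is a sum of pairwise independent indicators, with mean $(1+o(1))N/(ML^4)$. By Chebyshev's inequality and \eqref{size},
\begin{equation}
1-\PP(\scrG)\ll L^9M/N=L^{-3+o(1)}.
\end{equation}

Let $A\subset W$ be a union of cells, and $1\leq m\leq L$. For $1\leq h\leq H=\lfloor\sqrt N\rfloor$, define $\Theta_h$, $\xi_h$ and $\scrG_h$ in the same way from the shifted sequence $(\psi_{n-h})_n$. By stationarity,
\begin{equation}\label{shift}
\EE\big[\one_\scrG(\xi(A))_m\big]=\EE\Big[\frac1H\sum_{h=1}^H\one_{\scrG_h}(\xi_h(A))_m\Big].
\end{equation}
We bound the inner average for each fixed sequence $(\psi_n)_n$. Let $y_n$ be the solution of $y/M\equiv\psi_n$ in $(-3L,3L]$, if there is one. It is unique as $M>6L$. Let $\scrN\subset[-N,N]$ be the set of $n$ such that $((n+h)/N,y_n)\in A$ for at least one $1\leq h\leq H$. Then
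\begin{equation}\label{count}
\xi_h(A)\leq\#\{n\in\scrN\mid n+h\in S\}.
\end{equation}
We may assume that $\scrG_{h_0}$ occurs for some $h_0$, since otherwise the average vanishes. For $n\in\scrN$, the point $((n+h_0)/N,y_n)$ of $\Theta_{h_0}$ lies in a cell of $A$ or in a horizontally adjacent cell, because $H/N<L^{-2}$. Since $A$ consists of $L^4|A|$ cells, we get $\#\scrN\leq6|A|N/M$. By \eqref{count} and Lemma \ref{lem6}, applied to each $m$-tuple of distinct elements of $\scrN$, the inner average in \eqref{shift} is at most
\begin{equation}
\Big(\frac{6|A|N}M\Big)^m\Big(\frac{Cm\log\log N}{(\log N)^\kappa}\Big)^m .
\end{equation}
In view of \eqref{size}, this is (P3) with $\Lambda=(\log N)^{o(1)}=L^{o(1)}$. None of these estimates depends on the law of $(\theta_n)_n$. Theorem \ref{thm1} now gives (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (ii)]
For $0<s<M$, let $E_N(s)$ be the value of $P_N$ for the single interval $[0,s]$ and $k_1=0$. In terms of the normalised gaps, $E_N(s)=M^{-1}\sum_j\max(s_j-s,0)$. Hence, for $0<t<s$,
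\begin{equation}
\frac{E_N(s)-E_N(s+t)}t\leq1-G_N(s)\leq\frac{E_N(s-t)-E_N(s)}t .
\end{equation}
Since $G_N$ is monotone with values in $[0,1]$, it is uniformly within $\delta$ of $1-e^{-s}$ as soon as $E_N(s)$ is close enough to $e^{-s}$ at finitely many values of $s$. These values and the required accuracy depend only on $\delta$. So (ii) follows from (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2} (iii)]
Let $B_N$ be one of the exceptional events in (i) or (ii). Then $\sum_{N\geq2}\PP(B_N)/(N\log N)<\infty$, and so $\sum_{N\geq2}\one_{B_N}/(N\log N)<\infty$ almost surely. By Kronecker's lemma, the set of $N$ for which $B_N$ occurs has logarithmic density zero. Almost surely this holds for all rational $\delta$, all $k_j$ and all intervals with rational endpoints at once. A diagonal argument gives one set of logarithmic density one along which all these statistics converge. Moving an endpoint of an interval by $t$ changes $P_N$ by at most $|t|$, and so the convergence extends to all intervals.
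\end{proof}

The assumption that $S$ is sifted was used only to verify (P3). For $S=\NN$ and the polynomials of Example \ref{ex-poly}, conditions (P1) and (P2) still hold. Theorem \ref{thm1} thus reduces the Poisson law in measure for these sequences to the upper bound (P3), which we are unable to prove in that case.

\begin{appendix}

\section{Flat tori}

Theorem \ref{thm2} (i), and with it the statement on $P_N$ in (iii), extends to any flat torus $\RR^s/\scrL$, where $\scrL$ is a lattice of covolume one. Here $(\theta_n)_n$ is a stationary sequence in $\RR^s/\scrL$, for example a polynomial with vector coefficients as in Example \ref{ex-poly}, and $\beta,\gamma$ are Haar-distributed. The arcs $\gamma+M^{-1}I_j$ become the sets $\gamma+M^{-1/s}V_j$, for disjoint bounded coordinate boxes $V_j\subset\RR^s$, and $|I_j|$ becomes $\vol V_j$. We shear in the first coordinate only, and treat the others as a colour. The proof changes in the following places.

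\begin{enumerate}[A.]
\item By subdividing the boxes, we may assume that $V_j=I_j\times U_{i(j)}$, where $U_1,\ldots,U_q\subset\RR^{s-1}$ are disjoint boxes of volumes $v_1,\ldots,v_q>0$. The configuration $\Theta$ has a point $(n/N,y)$ of colour $i$ for each $y'\in U_i$ with $M^{-1/s}(y,y')\equiv\psi_n\bmod\scrL$. Let $\xi^{(i)}$ be the part of $\xi$ of colour $i$.

\item Translating $\beta$ and $\gamma$ in the first coordinate direction gives (P1) for the coloured process. The $\psi_n$ are again uniform and pairwise independent, and for large $N$ each $n$ gives at most one point of height in $(-3L,3L]$. So (P2) holds in the form
\begin{equation}
\EE\,\xi^{(i)}[I]=v_i|I|,\qquad\Var\xi^{(i)}(J\times I)\leq v_i|I| .
\end{equation}

\item In the definition of $\scrG$, multiply the threshold by $v_1+\cdots+v_q$. The proof of (P3) then applies to $\xi$ with the colours ignored. Lemma \ref{lem1} is unchanged.

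\item Each of the intervals $I_j$ and $I$ in Section \ref{sec1} now has a prescribed colour. The counts $F$ and $Z$, and the sums over points in Lemmas \ref{lem4} and \ref{lem5}, include only points of the prescribed colours. Lemma \ref{lem2} is unchanged. In Lemma \ref{lem3} there are $6qL^5$ coloured corners, which does not affect the bound on $\#\scrA$.

\item In \eqref{moments}, and in the proof of Theorem \ref{thm1}, each factor $|I_j|$ is replaced by $v_{i(j)}|I_j|=\vol V_j$. That proof needs disjointness only for intervals of the same colour, and this holds because the $V_j$ are disjoint.
\end{enumerate}

\end{appendix}

\end{document}
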